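\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Local rigidity of non-amenable groups of toral automorphisms}
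\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient algebraic condition for the smooth local rigidity of any finitely generated group of toral automorphisms that has two ergodic normal subgroups with amenable intersection. The group need not be finitely presented or contain an ergodic element. For every finitely presented ergodic group, we show that infinitesimal rigidity implies local rigidity as soon as the second cohomology is Hausdorff, with no tame splitting assumed. Finally, we prove that local rigidity of general groups of toral automorphisms is undecidable.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Gamma\subset GL(N,\ZZ)$ be a finitely generated group and let $\alpha$ be its action on $\TT^N$. A subgroup is \emph{ergodic} if it acts ergodically. Equivalently, its dual action on the lattice of frequencies has no finite orbit other than $0$.

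\begin{definition}
The action $\alpha$ is \emph{locally rigid} if every smooth action of $\Gamma$ that is $C^\infty$ close enough to $\alpha$ on a finite generating set is smoothly conjugate to $\alpha$. It is $C^{\infty,l,\infty}$ \emph{locally rigid} if $C^l$ closeness suffices.
\end{definition}

Which groups $\Gamma$ have this property? For higher rank lattices it was established by Hurder \cite{Hu}, Katok and Lewis \cite{KL}, and in general by Fisher and Margulis \cite{FM}. For abelian groups without rank-one factors it is due to Katok and Spatzier \cite{KS} in the Anosov case and to Damjanovi\'c and Katok \cite{DK} in general. See \cite{DF} for affine actions and \cite{SY} for nilmanifolds. Wang \cite{Wa} extended the KAM method of \cite{DK} to two non-abelian families. One consists of the nilpotent groups containing $A,B$ with $A^mB^n$ ergodic for all $(m,n)\neq0$. The other is generated by an ergodic matrix and by unipotent matrices that commute with it, satisfy $(u-1)^2=0$, and have no common fixed vector.

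Apart from the case of lattices, these arguments are built around an ergodic element of $\Gamma$, and for non-abelian groups they give only sufficient conditions. For a general finitely presented group there is Fisher's version \cite{Fi} of Weil's theorem \cite{We}. It requires a \emph{tame splitting} of the deformation complex, that is, solution operators in degrees one and two with a fixed loss of derivatives in all norms. Constructing this splitting is the main labor in \cite{DK} and \cite{Wa}.

We show that for ergodic groups of toral automorphisms the tame splitting can be replaced by a single inequality in the $C^0$ norm. This inequality can be checked by ordinary group cohomology, and this leads to a classification for a large class of groups.

\begin{definition}
A \emph{rank-one factor} of $\alpha$ is a non-zero rational subspace $E$ of frequencies whose stabilizer $\Gamma_E$ has finite index in $\Gamma$ and acts on $E$ through a virtually cyclic group. Its \emph{kernel} is $\Delta_E=\{\gamma\in\Gamma:\gamma k=k\text{ for all }k\in E\}$.
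\end{definition}

Such an $E$ is dual to a quotient torus on which $\Gamma_E$ acts virtually cyclically. Our higher rank assumption is the following.

\smallskip
\noindent$(\mathfrak H)$ \emph{$\Gamma$ has normal subgroups $H_1,H_2$ with amenable intersection, such that $H_1$ is ergodic and $H_2$ or its transpose is ergodic.}
\smallskip

We allow $H_1=H_2$, and the $H_i$ need not be finitely generated.

\subsection{Statement of the main results}

\begin{theorem}\label{th:1}
If $\Gamma$ satisfies $(\mathfrak H)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\alpha$ is locally rigid.
\item[(b)] $H^1(\Gamma,\Vect^\infty(\TT^N))=0$.
\item[(c)] $H^1(\Gamma,\RR^N)=0$, and no kernel of a rank-one factor fixes a non-zero vector of $\RR^N$.
\end{enumerate}
In that case $\alpha$ is $C^{\infty,l,\infty}$ locally rigid for some $l$.
\end{theorem}

\begin{corollary}\label{cor:1}
\begin{enumerate}
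\item Suppose that every finite index subgroup of $\Gamma$ is irreducible on $\QQ^N$ and that $\Gamma$ is not virtually cyclic. If $\Gamma$ has two infinite commuting normal subgroups, then $\alpha$ is locally rigid.
\item Suppose that $\Gamma$ has an ergodic nilpotent normal subgroup. Then $\alpha$ is locally rigid if and only if no kernel of a rank-one factor fixes a non-zero vector.
\end{enumerate}
\end{corollary}

Part (2) contains the rigidity theorems of \cite{DK} and \cite{Wa}, and makes the condition $(u-1)^2=0$ unnecessary. When $H_1$ and $H_2$ commute and contain generators of a $\ZZ^2$ of ergodic elements, rigidity follows easily from \cite{DK}. Here are two examples with no such $\ZZ^2$ in commuting normal subgroups.

Let $PSL(2,\ZZ)\times PSL(2,\ZZ)$ act on $\TT^9$ by $\mathrm{Sym}^2\otimes\mathrm{Sym}^2$. Part (1) applies to every finitely generated subgroup that meets both factors in non-amenable subgroups. Many of these are not finitely presented \cite{BR}. No amenable subgroup of any of them is ergodic.

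Next let $\Gamma\subset SL(4,\ZZ)$ consist of the matrices $\left(\begin{smallmatrix}A&B\\0&D\end{smallmatrix}\right)$ with $A,D\in SL(2,\ZZ)$. Take $H_1=\{A=1\}$ and $H_2=\{D=1\}$. There is no rank-one factor, and $H^1(\Gamma,\RR^4)=0$ because $-1\in\Gamma$. So $\alpha$ is locally rigid, although it fibers over the non-rigid action of $SL(2,\ZZ)$ on $\TT^2$.

The next theorem makes no assumption on the structure of the group. A finite presentation gives a linear operator $\cL$ whose kernel is the space of cocycles, see Section \ref{sec:setting}. The space $H^2(\Gamma,\Vect^\infty(\TT^N))$ is Hausdorff when $\cL$ has closed range.

\begin{theorem}\label{th:2}
Let $\Gamma$ be finitely presented and ergodic. If $H^1(\Gamma,\Vect^\infty(\TT^N))=0$ and $H^2(\Gamma,\Vect^\infty(\TT^N))$ is Hausdorff, then $\alpha$ is $C^{\infty,l,\infty}$ locally rigid for some $l$.
\end{theorem}

We do not know whether the assumption on $H^2$ can be dropped. Our last result shows that no effective criterion covers all groups.

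\begin{theorem}\label{th:3}
For some $N$, there is no algorithm that, given finitely many matrices generating an ergodic subgroup of $GL(N,\ZZ)$, decides whether its action on $\TT^N$ is locally rigid.
\end{theorem}

Sums along dual orbits and the comparison of two such sums come from \cite{DK}, and the use of polynomial growth along unipotent orbits comes from \cite{Wa}. An iteration with smoothing, in which the error is controlled only in a low norm, also appears in \cite{SY}. The asymptotic modules of Section \ref{sec:obs} are modeled on the regular Colombeau algebra \cite{Ob}. The deformations of Section \ref{sec:def} are a form of bending \cite{JM}, and Theorem \ref{th:3} uses Mihailova's fiber products \cite{Mi}.

\section{Setting of the problem and the KAM scheme}\label{sec:setting}

Fix a finite symmetric generating set $\cS$. The group acts on $W=\Vect^\infty(\TT^N)=C^\infty(\TT^N,\RR^N)$ by $(\gamma w)(x)=\gamma w(\gamma^{-1}x)$. Cocycles satisfy $\beta(\gamma\delta)=\beta(\gamma)+\gamma\beta(\delta)$, and coboundaries are $dv(\gamma)=v-\gamma v$. For $R\in W^{\cS}$ and a word $\mathbf r=\gamma_1\cdots\gamma_p$ in $\cS$, put
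\[
\cL_{\mathbf r}R=\sum_{j=1}^p\gamma_1\cdots\gamma_{j-1}R_{\gamma_j}.
\]
A \emph{relator} is a word equal to $1$ in $\Gamma$. Then $R$ extends to a cocycle if and only if $\cL_{\mathbf r}R=0$ for all relators. For a finite presentation, $\cL$ is the tuple of the $\cL_{\mathbf r}$ over the defining relators.

\smallskip
\noindent\textbf{Step 1}. \emph{Linearization.} Write the perturbed generators as $(\id+R_\gamma)\circ\gamma$. Conjugation by $\id+v$ replaces $R$ by $R-dv$, up to quadratic terms.

\smallskip
\noindent\textbf{Step 2}. \emph{Solving the coboundary equation.} For every ergodic $\Gamma$ we construct a tame operator $\Omega\colon W^{\cS}\to W$ such that $\cE=1-d\Omega$ vanishes on coboundaries (Proposition \ref{po:omega}).

\smallskip
\noindent\textbf{Step 3}. \emph{Bounding the obstruction.} We look for a finite set $\mathcal R$ of relators and constants $\theta\in(0,1]$, $s_1\ge1$ and $C$ such that
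\begin{equation}\label{eq:key}
\norm{\cE R}_{C^0}\le C\Big(\max_{\mathbf r\in\mathcal R}\norm{\cL_{\mathbf r}R}_{C^0}\Big)^{\theta}\norm{R}_{C^{s_1}}^{1-\theta}\qquad\text{for all }R\in W^{\cS}.
\end{equation}
Section \ref{sec:obs} reduces this to the vanishing of a cohomology group, which is computed in Section \ref{sec:van}.

\smallskip
\noindent\textbf{Step 4}. \emph{Iteration.} Inequality \eqref{eq:key} alone implies local rigidity (Proposition \ref{po:kam}).

\subsection{Notation and basic facts}
\begin{enumerate}
\item $L=\ZZ^N$ is the lattice of frequencies, with the dual action written $\gamma k$. The space $V=\CC^N$ carries the standard representation $\rho$. We write $w(k)\in V$ for Fourier coefficients, so $(\gamma w)(k)=\rho(\gamma)w(\gamma^{-1}k)$. Put $\norm w_s=\sup_k(1+\abs k)^s\abs{w(k)}$. These norms agree with the $C^s$ norms up to a fixed shift of $s$.

\item Constants $c,C,\tau>0$ may depend on the finitely many group elements under discussion, but not on $k$. Subspaces of $L$ are rational.

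\item $\Gamma^0$ is the finite index normal subgroup of elements congruent to $1$ modulo $3$. It is \emph{neat}: the eigenvalues of each $\delta\in\Gamma^0$ generate a torsion-free group, so $\langle\delta\rangle$ has connected Zariski closure \cite[\S17]{Bo}. Hence $\delta$ preserves every vector and every subspace preserved by one of its non-zero powers. A subgroup of $\Gamma^0$ has connected Zariski closure and has torsion-free image on any invariant subspace.

\item An element $g$ \emph{expands} $k$ if $k$ has a non-zero component in a generalized eigenspace of $g$ whose eigenvalue is not a root of unity. The set of these $k$ is $X(g)$. Its complement is a subspace, on which $\abs{g^nk}\le C(1+\abs n)^N\abs k$. For unipotent $u$ put $X'(u)=\{k:uk\ne k\}$. We also put
\[
m_g(k)=\min_{n\ge0}\abs{g^{-n}k},\qquad \mu_g(k)=\min_{n\in\ZZ}\abs{g^nk}.
\]

\item Two elements $g,h$ are \emph{independent at $k$} if $g^ah^bk\neq k$ for all $(a,b)\in\ZZ^2\setminus0$.
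\end{enumerate}

\section{Orbit growth for the dual action}

In this section $L$ may be replaced by any invariant subquotient lattice. Let $g,h$ commute on $L$. For $k\ne0$ let $\mathrm{Ch}(k)$ be the set of joint eigenvalues $(\lambda,\lambda')$ of $(g,h)$ whose generalized eigenspace carries a non-zero component of $k$. Define
\[
p_k(a,b)=\max_{(\lambda,\lambda')\in\mathrm{Ch}(k)}\big(a\log\abs\lambda+b\log\abs{\lambda'}\big),\qquad(a,b)\in\RR^2 .
\]
Only finitely many functions $p_k$ occur, and $p_k$ depends only on the $\langle g,h\rangle$-orbit of $k$. The first part of the next lemma is a form of Katznelson's lemma \cite{Ka}.

\begin{lemma}\label{le:growth}
We have $\abs{g^ah^bk}\ge c\abs k^{-C}e^{p_k(a,b)}$ for $(a,b)\in\ZZ^2$. The function $p_k$ is non-negative and its zero set is a rational subspace of $\RR^2$. The element $g^ah^b$ expands $k$ if and only if $p_k(a,b)>0$.
\end{lemma}

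\begin{proof}
Triangularize $g$ and $h$ over $\overline\QQ$ on each joint generalized eigenspace. The last non-zero coordinate of the $(\lambda,\lambda')$-component of $k$ is the value at $k$ of one of finitely many linear forms with algebraic coefficients. By Liouville's inequality its modulus is at least $c\abs k^{-C}$. The element $g^ah^b$ multiplies it by $\lambda^a\lambda'^b$. This gives the estimate.

The set $\mathrm{Ch}(k)$ is Galois invariant and consists of pairs of units. So the linear forms defining $p_k$ sum to zero. Thus $p_k\geq0$, and $p_k$ vanishes exactly on their common kernel. There are finitely many algebraic integers of degree at most $N$ with all conjugates below a given bound. Hence these forms map $\ZZ^2$ to a discrete group, and their common kernel is rational. The last assertion is Kronecker's theorem.
\end{proof}

\begin{lemma}\label{le:rays}
\begin{enumerate}
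\item If $k\in X(g)$, then $\abs{g^nk}\ge c\abs k^{-C}e^{\tau\abs n}$ for all $n\in\ZZ$, and
\[
\max\{m_g(k),m_{g^{-1}}(k)\}\ge c\abs k\,(\log2\abs k)^{-N}.
\]
\item If $u$ is unipotent and $k\in X'(u)$, then $\abs{u^nk-u^{n'}k}\ge c\abs{n-n'}$, and
\[
\max\{m_u(k),m_{u^{-1}}(k)\}\ge c\abs k^{1/(N+1)}.
\]
\item If $H\subset\Gamma$ has no finite orbit on $L\setminus0$, then finitely many sets $X(g)$ with $g\in H\cap\Gamma^0$ cover $L\setminus0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound is Lemma \ref{le:growth} with $h=1$. Split $k$ according to the eigenvalues of modulus $\ge1$ and $<1$. One of the two parts has norm at least $\abs k/2$. So for one sign, $\abs{g^{\pm n}k}\ge c(1+n)^{-N}\abs k$ for all $n\ge0$. Use this for $n\le C\log2\abs k$ and the first bound for larger $n$.

(2) Take $j\ge2$ with $(u-1)^jk=0\ne(u-1)^{j-1}k$. Then $(u-1)^{j-2}$ maps $u^nk-u^{n'}k$ to $(n-n')(u-1)^{j-1}k$, which gives the first bound. If $\abs{u^nk}\le T$ and $\abs{u^{-n'}k}\le T$ with $n,n'\ge0$, then $n\le CT$. Hence $\abs k\le CT^{N+1}$.

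(3) The vectors expanded by no element of $H\cap\Gamma^0$ form an invariant subspace. By neatness $H\cap\Gamma^0$ acts on it by unipotent elements. If it were non-zero, Kolchin's theorem would give a finite $H$-orbit. So it is zero, and finitely many of the subspaces $L\setminus X(g)$ already have zero intersection.
\end{proof}

\subsection{The twisted coboundary equation}
For $k\in X(g)$ define
\[
T_gw(k)=\sum_{n\ge0}\rho(g)^nw(g^{-n}k).
\]
If $g$ is unipotent on both $L$ and $V$, we use the same formula on $X'(g)$. In both cases Lemma \ref{le:rays} gives $\sum_{n\ge0}\norm{\rho(g)^n}\abs{g^{-n}k}^{-s_0}\le C\abs k^C$ for some $s_0$. Therefore
\begin{equation}\label{eq:ray}
\abs{T_gw(k)}\le C\norm w_{s+s_0}\abs k^C\,m_g(k)^{-s}\qquad(s\ge0),
\end{equation}
where $C$ and $s_0$ do not depend on $s$. On the domain of definition,
\begin{equation}\label{eq:T}
T_g(1-g)w=w,\qquad\gamma T_gw=T_{\gamma g\gamma^{-1}}\gamma w.
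\end{equation}

\begin{proposition}\label{po:omega}
If $\Gamma$ is ergodic, there are a linear map $\Omega\colon W^{\cS}\to W$ and an integer $\sigma$ such that $d\Omega d=d$ and $\norm{\Omega R}_{C^r}\le C_r\norm R_{C^{r+\sigma}}$ for all $r\ge0$.
\end{proposition}

\begin{proof}
Choose a finite symmetric set of elements $g$ such that the sets $X(g)$ cover $L\setminus0$, and a word $\mathbf g$ for each of them. For $k\ne0$ pick such a $g$ with $k\in X(g)$ and $m_g(k)\ge c\abs k(\log2\abs k)^{-N}$, making the same choice for $k$ and $-k$. Put $\Omega R(k)=T_g(\cL_{\mathbf g}R)(k)$. By \eqref{eq:ray},
\[
\abs{\Omega R(k)}\le C_s\norm R_{s+s_0}\abs k^{C+1-s}.
\]
Since $\cL_{\mathbf g}dv=(1-g)v$, we have $\Omega dv(k)=v(k)$. On constant vector fields let $\Omega$ be any real linear map with $d\Omega d=d$.
\end{proof}

\section{The obstructions of an almost cocycle}\label{sec:obs}

A \emph{scale} is a sequence $K=K_\nu\to\infty$. We consider sequences of functions $L\setminus0\to V$ and usually omit the index $\nu$. The symbol $O(\cdot)$ refers to $\nu\to\infty$.

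Let $\cW$ be the space of sequences $w$ for which there is $C$ with $\norm w_s=O(K^C)$ for every $s$. We identify $w$ with zero if it is \emph{negligible}, meaning that $\norm w_s=O(K^{-A})$ for all $s$ and $A$. Since $\norm w_s^2\le\norm w_0\norm w_{2s}$, it is enough to check this for $s=0$. The space $\cW$ is a $\Gamma$-module.

\begin{proposition}\label{po:crit}
Let $\Gamma$ be ergodic. If $H^1(\Gamma,\RR^N)=0$ and $H^1(\Gamma,\cW)=0$ for every scale, then \eqref{eq:key} holds.
\end{proposition}

\begin{proof}
List the relators as $\mathbf r_1,\mathbf r_2,\dots$. If \eqref{eq:key} fails for all choices of the constants, there are $R_\nu$ with
\[
\norm{R_\nu}_{C^\nu}=1,\qquad\norm{\cE R_\nu}_{C^0}>\nu\max_{j\le\nu}\norm{\cL_{\mathbf r_j}R_\nu}_{C^0}^{1/\nu}.
\]
Put $K_\nu=\nu/\norm{\cE R_\nu}_{C^0}$. This is a scale, because $\cE R_\nu$ is bounded in $C^0$. The sequence $R$ is $O(1)$ in every norm, and $\cL_{\mathbf r}R$ is negligible for each relator. So the non-constant part of $R$ defines a cocycle with values in $\cW$. It is a coboundary, and hence the non-constant part of $\cE R$ is negligible.

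On constants, finitely many relators cut out the cocycles, and these are coboundaries. So $\abs{\cE R(0)}\le C\max_{j\le j_0}\abs{\cL_{\mathbf r_j}R(0)}$, which is negligible too. This contradicts $\norm{\cE R}_{C^0}\ge1/K$.
\end{proof}

The sums $T_gw$ need not decay, so we use a second module. Let $\cD$ be the space of sequences $e$ with $\sup_k\abs k^{-C}\abs{e(k)}=O(K^C)$ for some $C$. We identify $e$ with zero if for every $A$ there is $\eta>0$ with
\[
\sup_{\abs k\le K^\eta}\abs{e(k)}=O(K^{-A}).
\]
The natural map $\cW\to\cD$ is injective, since an element of $\cW$ is $O(K^{-A})$ on $\abs k>K^\eta$ for all $A$ and $\eta$. Elements of both modules can be restricted to subsets of $L\setminus0$. An identity that holds on each of finitely many subsets holds on their union.

Let $m$ be a positive function of $k$. We say that $e\in\cD$ \emph{has height $m$} if it has a representative for which, for some $C$ and every $s\geq0$,
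\[
\sup_k\abs k^{-C}m(k)^s\abs{e(k)}=O(K^C).
\]
Elements of $\cW$ have height $\abs k$. Conversely, an element of height $m\ge c\abs k^{c}$ lies in $\cW$.

\begin{lemma}\label{le:exp}
Let $Y\subset L\setminus0$ be invariant under $\gamma_1,\dots,\gamma_p$, and let $e\in\cD^r$ have height $m$ on $Y$. Suppose that $e(k)=\sum_iB_i\,e(\gamma_ik)$ holds in $\cD^r$ on $Y$, with constant matrices $B_i$. Suppose also that
\[
m(\gamma_{i_1}\cdots\gamma_{i_j}k)\ge c\abs k^{-C}e^{\tau j}
\]
for all $k\in Y$ and all words. Then $e=0$ on $Y$.
\end{lemma}

\begin{proof}
Fix $A$. For some $\eta\in(0,1)$ the equation holds with error $O(K^{-A-2})$ when $\abs k\le K^\eta$. Iterate it $j=\lfloor\zeta\log K\rfloor$ times. Take $\zeta>0$ so small that the frequencies and the sum of the norms of the coefficients grow by a factor at most $K^{\eta/2}$. Let $\abs k\le K^{\eta'}$, where $\eta'\le\eta/2$ is small compared with $\zeta$. The errors add up to $O(K^{-A})$. The remaining terms are taken at frequencies where $m\ge cK^{\tau\zeta/2}$. Their sum is $O(K^{C-s\tau\zeta/2})$ for every $s$, with $C$ independent of $s$.
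\end{proof}

\begin{lemma}\label{le:poly}
Let $\delta$ preserve $Y\subset L\setminus0$ and expand no point of $Y$. Let $m(k)$ be the least norm of a point of a set $O(k)\subset L\setminus 0$. Suppose that for each $k\in Y$ the sets $O(\delta^jk)$, $j\in\ZZ$, are pairwise disjoint. If $e\in\cD$ has height $m$ and $\delta e=e$ on $Y$, then $e=0$ on $Y$.
\end{lemma}

\begin{proof}
Split $V$ according to the eigenvalues of $\rho(\delta)$ of modulus $\le1$ and $>1$, and treat the two components of $e$ separately. Replacing $\delta$ by $\delta^{-1}$ for the second one, we may assume $\norm{\rho(\delta)^j}\le C(1+j)^N$ for $j\ge0$.

Fix $A$, and take $\eta\in(0,1)$ such that $e(k)=\rho(\delta)e(\delta^{-1}k)+O(K^{-A-1})$ for $\abs k\le K^\eta$. Put $T=K^\zeta$. There are at most $CT^N$ lattice points of norm at most $T$. By disjointness, each $k\in Y$ has some $j\in[0,CT^N]$ with $m(\delta^{-j}k)>T$. Iterate the equation $j$ times. Frequencies and coefficients grow by a factor at most $K^{C\zeta}$. For small $\zeta$ and $\abs k\le K^{\eta/2}$, the errors add up to $O(K^{-A})$. The last term is $O(K^{C-s\zeta})$ for every $s$.
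\end{proof}

\begin{lemma}\label{le:inv}
Let $\Theta\subset\Gamma^0$ preserve $Y$, and let $w\in\cW$ be $\Theta$-invariant on $Y$. Then, on $Y$, it is supported on $L^\Theta$ and takes values in $V^\Theta$.
\end{lemma}

\begin{proof}
Finitely many $\delta\in\Theta$ cut out $L^\Theta$ and $V^\Theta$. If $\delta k\ne k$, the $\delta$-orbit of $k$ is infinite by neatness. Apply Lemma \ref{le:exp} on $X(\delta)$, and Lemma \ref{le:poly} with $O(k)=\{k\}$ to the other points moved by $\delta$. On $L^\Theta$, each $(1-\rho(\delta))w$ is negligible.
\end{proof}

Let $\beta\colon\Gamma\to\cW$ be a cocycle. On $X(g)$, or on $X'(g)$ in the unipotent case, define elements of $\cD$ by
\[
v_g=T_g\beta(g),\qquad D_g=v_g-v_{g^{-1}}.
\]
We call $D_g$ the \emph{obstruction} of $g$. By \eqref{eq:ray}, $v_g$ has height $m_g$ and $D_g$ has height $\mu_g$.

\begin{lemma}\label{le:v}
\begin{enumerate}
\item $v_{\gamma g\gamma^{-1}}=\gamma v_g+\beta(\gamma)$ and $D_{\gamma g\gamma^{-1}}=\gamma D_g$. In particular, if $\gamma$ commutes with $g$, then $\beta(\gamma)=(1-\gamma)v_g$ and $\gamma D_g=D_g$.
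\item If $D_g=0$ on a set $Y$, then the restriction of $v_g$ to $Y$ lies in $\cW$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g'=\gamma g\gamma^{-1}$ the cocycle identity gives $\beta(g')=(1-g')\beta(\gamma)+\gamma\beta(g)$. Apply $T_{g'}$ and \eqref{eq:T} to get (1). For (2), represent $v_g$ at each $k\in Y$ by whichever of $v_g(k)$ and $v_{g^{-1}}(k)$ has the larger height, and use Lemma \ref{le:rays}.
\end{proof}

\section{Vanishing of the obstructions}\label{sec:van}

Suppose that a cocycle $\beta$ vanishes on a normal subgroup $U\subset\Gamma^0$ of $\Gamma$. Then it factors through $\Gamma/U$ and its values are $U$-invariant. By Lemma \ref{le:inv} we may replace $(\Gamma,L,V)$ by $(\Gamma/U,L^U,V^U)$. We call this \emph{reduction modulo $U$}. The lemmas above apply unchanged after such a reduction.

\subsection{Unipotent normal subgroups}

\begin{proposition}\label{po:U}
Let $\Gamma$ be ergodic and let $U\subset\Gamma^0$ be a unipotent normal subgroup of $\Gamma$. Every cocycle $\beta\colon\Gamma\to\cW$ is cohomologous to one that vanishes on $U$.
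\end{proposition}

\begin{proof}
The group $U$ is finitely generated and nilpotent. We go up its lower central series, reducing modulo each term in turn. So it is enough to treat an abelian normal subgroup $Z=\langle z_1,\dots,z_r\rangle$ acting unipotently on $L$ and $V$. We cover $L\setminus0$ by finitely many $Z$-invariant sets, on each of which $\beta|_Z$ is the coboundary of an element of $\cW$. Making these sets disjoint then proves the proposition.

\smallskip
\noindent\textbf{Step 1}. \emph{Frequencies at which two generators $u,z$ of $Z$ are independent.} These form a $Z$-invariant subset of $X'(u)$. The obstruction $D_u$ is $z$-invariant. It vanishes on this set by Lemma \ref{le:poly}, with $\delta=z$ and $O(k)=\langle u\rangle k$. By Lemma \ref{le:v}, there we have $v_u\in\cW$ and $\beta|_Z=dv_u$.

\smallskip
\noindent\textbf{Step 2}. \emph{The remaining frequencies are expanded in a quotient on which $Z$ acts trivially.} Let $\mathfrak z$ be the rational span of the commuting nilpotent operators $\log z$ on $L\otimes\QQ$. Put $L_j=\{k\in L:\mathfrak z^jk=0\}$. This filtration is $\Gamma$-invariant. For $k\in L_j\setminus L_{j-1}$ let $\bar k$ be the image of $k$ in $L_j/L_{j-1}$, a lattice on which $Z$ acts trivially.

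Suppose that no two generators are independent at $k$. We claim that $\ell=\mathfrak z^{j-1}k$ is a line. This is clear for $j=1$. For $j\ge2$ take a generator $u$ with $uk\ne k$. Dependence gives $\mathfrak zk=\QQ(\log u)k$. By commutativity, $\ell=\QQ(\log u)^{j-1}k$.

Let $k_0$ be a primitive vector of $\ell$. Choose $g$ expanding $k_0$ from a fixed finite set given by Lemma \ref{le:rays}(3). We have $g^n\ell=\mathfrak z^{j-1}g^nk$. So this line contains a non-zero vector $Pg^nk$, with $P$ in a fixed basis of $\mathfrak z^{j-1}$ consisting of integer operators. Since $g^nk_0$ is primitive and $P$ kills $L_{j-1}$, we get $\abs{g^nk_0}\le C\abs{g^n\bar k}$. Hence $g$ expands $\bar k$.

It remains to treat finitely many sets of the form
\[
Y=\{k\in L_j\setminus L_{j-1}:\ g\text{ expands }\bar k\}.
\]
Each is invariant under $g$ and $Z$, and is contained in $X(g)$.

\smallskip
\noindent\textbf{Step 3}. \emph{On $Y$ we have $\beta|_Z=dv_g$ in $\cD$.} Put $e(z)=\beta(z)-(1-z)v_g$. This is a cocycle on $Z$. We have $gv_g=v_g-\beta(g)$, and $\beta(z')=(1-z')\beta(g)+g\beta(z)$ for $z'=gzg^{-1}$. It follows that $g\,e(z)=e(gzg^{-1})$.

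Expand the right side of $e(z_i)=g\,e(g^{-1}z_ig)$ by the cocycle identity. We obtain an equation for the vector $(e(z_i))_i$ as in Lemma \ref{le:exp}, in which every map of frequencies acts on $\bar k$ as $g^{-1}$. This vector has height $\min_{n\ge0}\abs{g^{-n}\bar k}$. Lemmas \ref{le:rays}(1) and \ref{le:exp} give $e=0$.

\smallskip
\noindent\textbf{Step 4}. \emph{The solution can be taken in $\cW$.} If $j=1$, then $Z$ acts on $Y$ only through $\rho$. Let $d_Z\colon V\to V^r$ be the map $v\mapsto((1-\rho(z_i))v)_i$, and choose a linear $B$ with $d_ZBd_Z=d_Z$. By Step 3, $B(\beta(z_i))_i\in\cW$ is a solution on $Y$.

Let $j\ge2$. Step 3 applies to both $g$ and $g^{-1}$, so $D_g$ is $Z$-invariant on $Y$. The sets $X'(z_i)$ cover $Y$. For $k\in Y\cap X'(z_i)$, the $\langle g\rangle$-orbits of the points $z_i^nk$ are pairwise disjoint, because $\bar k$ has an infinite $g$-orbit. Lemma \ref{le:poly} gives $D_g=0$ on $Y$. Hence $v_g\in\cW$ on $Y$.
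\end{proof}

\subsection{Commuting normal subgroups}

\begin{lemma}\label{le:ends}
Let $g,h\in\Gamma$ commute. On $X(g)\cap X(h)$ we have $D_g=\varepsilon D_h$, where the sign $\varepsilon=\varepsilon(k)$ depends only on the function $p_k$ of the pair $(g,h)$.
\end{lemma}

\begin{proof}
Work on the invariant set where $p_k$ is a given function $p$. The zero set of $p$ is the origin or a line different from the axes. So there are $\varepsilon=\pm1$ and $\tau>0$ such that $p(a,\varepsilon b)\ge\tau(\abs a+\abs b)$ whenever $ab\ge0$. By Lemma \ref{le:v}(1), $v_g-v_{h^\varepsilon}$ is invariant under $g$ and $h$. It has height $m=\min\{m_g,m_{h^\varepsilon}\}$, and Lemma \ref{le:growth} gives
\[
m\big((gh^\varepsilon)^{-j}k\big)\ge c\abs k^{-C}e^{\tau j}.
\]
So $v_g=v_{h^\varepsilon}$ by Lemma \ref{le:exp}. In the same way $v_{g^{-1}}=v_{h^{-\varepsilon}}$.
\end{proof}

An \emph{eigencharacter} of a group on $E$ is the character of a common eigenvector in $E\otimes\CC$. There are finitely many of them.

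\begin{lemma}\label{le:dich}
Let $g\in\Gamma^0$ and a subgroup $\Theta\subset\Gamma^0$ preserve a subspace $E\subset L$, and suppose that $g$ commutes with $\Theta$ on $E$. Suppose that $D_g$ is $\Theta$-invariant on $E\cap X(g)$. Then $D_g=0$ on $E\cap X(g)$ outside the subspaces $E^{\ker\chi}$. Here $\chi$ runs over the eigencharacters of $\langle\Theta,g\rangle$ on $E$ that have infinite cyclic image and satisfy $\chi(g)\ne1$.
\end{lemma}

\begin{proof}
Fix $\delta\in\Theta$. We first show that $D_g=0$ on the set of $k\in E\cap X(g)$ at which $g$ and $\delta$ are independent. Fix the function $p_k$ of this pair. If it has no non-trivial zero, then $\mu_g(\delta^{-j}k)\ge c\abs k^{-C}e^{\tau j}$, and Lemma \ref{le:exp} applies. Otherwise it vanishes at an integer point $(a,b)$ with $b\ne0$. Then $g^a\delta^b$ does not expand $k$. Lemma \ref{le:poly} applies to this element, with $O(k)=\langle g\rangle k$.

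If $k\in X(g)$ and $g^a\delta^bk=k$ with $(a,b)\ne0$, then $(a,b)$ spans the zero set of $p_k$. By neatness we may take $(a,b)$ primitive, which leaves finitely many possibilities. So the points of $E\cap X(g)$ where $g$ and $\delta$ are dependent are cut out by a finite union of subspaces. By the Noetherian property, finitely many $\delta$ give the same intersection of these unions as all of $\Theta$. Hence $D_g=0$ outside the set of $k$ at which every $\delta\in\Theta$ is dependent with $g$.

Let $k\in E\cap X(g)$ be such a point, and let $F$ be the span of $\langle g\rangle k$. Each $\delta\in\Theta$ has a non-zero power that preserves $F$ and agrees on $F$ with a power of $g$. By neatness $\delta$ preserves $F$. Since $F$ is a cyclic $\QQ[g]$-module, $\delta|_F$ is a polynomial in $g|_F$. So the image of $\langle\Theta,g\rangle$ on $F$ is an abelian group of integer matrices, and is therefore finitely generated. It is torsion-free and of rank one, hence infinite cyclic. Choose an eigencharacter $\chi$ on $F$ such that $\chi(g)$ is not a root of unity. It is faithful on this cyclic group, so $k\in E^{\ker\chi}$.
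\end{proof}

\begin{proposition}\label{po:main}
Suppose that $(\mathfrak H)$ holds and that no kernel of a rank-one factor fixes a non-zero vector. Then $H^1(\Gamma,\cW)=0$ for every scale.
\end{proposition}

\begin{proof}
Let $\beta$ be a cocycle.

\smallskip
\noindent\textbf{Step 1}. \emph{Reduction to commuting subgroups.} Replace $H_i$ by $H_i\cap\Gamma^0$. This preserves $(\mathfrak H)$. The normal subgroup $U=[H_1,H_2]$ lies in $H_1\cap H_2$, so it is virtually solvable by the Tits alternative. Let $G$ be the Zariski closure of $\Gamma^0$. The closure of $U$ is connected, solvable and normal in $G$, and it lies in $[G,G]$. Hence it is unipotent.

By Proposition \ref{po:U} we may reduce modulo $U$. Now $H_1$ and $H_2$ commute, $H_1$ has no finite orbit on $L\setminus0$, and
\begin{equation}\label{eq:alt}
L^{H_2}=0\quad\text{or}\quad V^{H_2}=0.
\end{equation}

\noindent\textbf{Step 2}. \emph{$D_g=0$ on $X(g)$ for every $g\in H_1$.} By Lemma \ref{le:v}, $D_g$ is $H_2$-invariant. Apply Lemma \ref{le:dich} with $\Theta=H_2$ and $E=L$. It remains to consider one subspace $F_0=L^{\ker\chi}\neq0$, where $\chi$ is an eigencharacter of $\langle H_2,g\rangle$ as in that lemma.

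If $\chi(H_2)=1$, then $H_2$ fixes $F_0$ pointwise. So on $F_0$ the obstruction takes values in $V^{H_2}$, which is zero by \eqref{eq:alt}.

Otherwise choose $h\in H_2$ such that $\chi(h)$ generates $\chi(H_2)$. A non-zero power of $g$ agrees with a non-zero power of $h$ on $F_0$. Thus $F_0\cap X(g)=F_0\cap X(h)$. Put $F=L^{H_2\cap\ker\chi}\supset F_0$. By Lemma \ref{le:ends} it is enough to prove that $D_h=0$ on $F\cap X(h)$.

The group $\Gamma$ permutes the finitely many common eigenspaces of $H_2$. By neatness $\Gamma^0$ preserves each of them, so it fixes $\chi|_{H_2}$. Consequently $\Gamma^0$ preserves $F$ and commutes with $h$ on $F$. We need the following fact.

\smallskip
$(*)$ \emph{Let $F'\subset F$ be a $\Gamma^0$-invariant subspace. If $\gamma\in\Gamma$ preserves $F'$ and commutes with $h$ on $F'$, then $\gamma D_h=D_h$ on $F'\cap X(h)$.}
\smallskip

Indeed, $h'=\gamma h\gamma^{-1}$ lies in $H_2$ and agrees with $h$ on $F'$. For $g'\in H_1$, the pairs $(g',h)$ and $(g',h')$ have the same functions $p_k$ on $F'$. By Lemma \ref{le:ends}, $D_h=\varepsilon D_{g'}=D_{h'}$ on $F'\cap X(h)\cap X(g')$. Finitely many sets $X(g')$ cover $L\setminus0$, and $D_{h'}=\gamma D_h$. This proves $(*)$.

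By $(*)$ with $F'=F$, Lemma \ref{le:dich} applies to $h$, with $\Theta=\Gamma^0$ and $E=F$. So $D_h=0$ outside finitely many non-zero subspaces $F'\subset F$ on which $\Gamma^0$ acts through a cyclic group. Each $F'$ spans a rank-one factor. By $(*)$ again, $D_h$ is invariant on $F'\cap X(h)$ under the kernel of this factor. The kernel fixes these frequencies and fixes no non-zero vector of $V$. So $D_h=0$ on $F'\cap X(h)$ as well.

\smallskip
\noindent\textbf{Step 3}. \emph{Gluing.} By Step 2 and Lemma \ref{le:v}, for each $g\in H_1$ we have $v_g\in\cW$ and $\beta|_{H_2}=dv_g$ on $X(g)$. For $g,g'\in H_1$, the difference $v_g-v_{g'}$ is therefore $H_2$-invariant on $X(g)\cap X(g')$. It vanishes by Lemma \ref{le:inv} and \eqref{eq:alt}.

Finitely many sets $X(g)$ cover $L\setminus0$. So there is $v\in\cW$ that equals $v_g$ on $X(g)$ for every $g\in H_1$. As $H_1$ is normal, Lemma \ref{le:v}(1) gives $v=\gamma v+\beta(\gamma)$ on each set $\gamma X(g)$, and hence everywhere. Thus $\beta=dv$.
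\end{proof}

\section{The error and the iteration}

In this section $\abs{\,\cdot\,}_r$ denotes the $C^r$ norm. We use the standard interpolation, smoothing, composition and inversion estimates \cite[Part II]{Ha}. Let $J_t$ be smoothing operators with
\[
\abs{J_tR}_{r'}\le Ct^{r'-r}\abs R_r,\qquad\abs{(1-J_t)R}_r\le Ct^{r-r'}\abs R_{r'}\qquad(r\le r'),
\]
where $C$ depends on $r$ and $r'$.

\begin{lemma}\label{le:err}
Suppose that the maps $f_\gamma=(\id+R_\gamma)\circ\gamma$, $\gamma\in\cS$, define an action of $\Gamma$. For each relator $\mathbf r$, if $\abs R_0$ is small enough, then $\abs{\cL_{\mathbf r}R}_0\le C_{\mathbf r}\abs R_0\abs R_1$.
\end{lemma}

\begin{proof}
Let $\mathbf r=\gamma_1\cdots\gamma_p$ and $w_j=\gamma_1\cdots\gamma_{j-1}R_{\gamma_j}$. The relation says that $(\id+w_1)\circ\dots\circ(\id+w_p)$ is an integer translation of $\RR^N$. This translation is small, so it is trivial. By the mean value theorem, the composition differs from $\id+\sum_jw_j$ by at most $C\abs R_0\abs R_1$.
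\end{proof}

\begin{proposition}\label{po:kam}
If $\Gamma$ is finitely generated and ergodic and \eqref{eq:key} holds, then $\alpha$ is $C^{\infty,l,\infty}$ locally rigid for some $l$.
\end{proposition}

\begin{proof}
\textbf{One step.} Put $v=\Omega J_tR$, so that $\abs v_r\le C_rt^\sigma\abs R_r$. Suppose that $\abs R_1$ and $\abs v_1$ are small. Define $R'$ by
\[
(\id+v)^{-1}\circ f_\gamma\circ(\id+v)=(\id+R'_\gamma)\circ\gamma.
\]
The composition and inversion estimates give
\begin{equation}\label{eq:high}
\abs{R'}_r\le C_r(\abs R_r+\abs v_r)\le C_rt^\sigma\abs R_r\qquad(r\ge1).
\end{equation}
We also have the identity
\[
R'_\gamma=R_\gamma-dv(\gamma)+\big[R_\gamma\circ(\id+\gamma v)-R_\gamma\big]-\big[v\circ(\id+R'_\gamma)-v\big].
\]
The last bracket is at most $\frac12\abs{R'}_0$. Moreover $R-dv=\cE R+d\Omega(1-J_t)R$. By \eqref{eq:key} and Lemma \ref{le:err}, $\abs{\cE R}_0\le C\abs R_0^\theta\abs R_{s_1}$. So for $l\ge\sigma$,
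\begin{equation}\label{eq:low}
\abs{R'}_0\le C_l\big(\abs R_0^\theta\abs R_{s_1}+t^{\sigma-l}\abs R_l+t^\sigma\abs R_0\abs R_1\big).
\end{equation}

\noindent\textbf{Induction.} Put
\[
\kappa=1+\frac\theta2,\qquad a=\frac{2(\sigma+2)}\theta,\qquad b=\frac{2(\sigma+1)}\theta,
\]
and fix an integer $l\ge\max\{(a+b)s_1,\ \sigma+b+\kappa a+1\}$. Let $t_{n+1}=t_n^\kappa$, with $t_0$ large. Apply the step above with $t=t_n$ to pass from $R^{(n)}$ to $R^{(n+1)}$, and call the vector field used $v_n$. We claim that
\[
\abs{R^{(n)}}_0\le t_n^{-a},\qquad\abs{R^{(n)}}_l\le t_n^b.
\]
This holds for $n=0$ if the perturbation is $C^l$ small. Assume it for $n$. Interpolation gives $\abs{R^{(n)}}_{s_1}\le Ct_n^{1-a}$, and so $\abs{v_n}_1\le Ct_n^{\sigma+1-a}$ is small. Then \eqref{eq:low} and \eqref{eq:high} give
\[
\abs{R^{(n+1)}}_0\le Ct_n^{-\kappa a-1},\qquad\abs{R^{(n+1)}}_l\le Ct_n^{\kappa b-1}.
\]
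This proves the claim.

\smallskip
\noindent\textbf{Convergence.} Fix any $r\geq1$. By \eqref{eq:high}, the ratio $\abs{R^{(n)}}_r/t_n^b$ is non-increasing once $t_n\ge C_r$, so it is bounded. Interpolating between $C^0$ and a sufficiently high norm gives $\abs{R^{(n)}}_r=O(t_n^{1-a})$ for every $r$. Hence $\sum_n\abs{v_n}_r<\infty$ for every $r$, and $\sum_n\abs{v_n}_1$ is small. The compositions $(\id+v_0)\circ\dots\circ(\id+v_n)$ therefore converge in $C^\infty$ to a diffeomorphism. It conjugates the perturbed action to $\alpha$.
\end{proof}

\section{Deformations}\label{sec:def}

\begin{lemma}\label{le:def}
Let $\Gamma$ be ergodic, and let $\alpha_t$ be a smooth family of actions with $\alpha_0=\alpha$. If the cocycle $\beta(\gamma)=\frac d{dt}\big|_{t=0}\alpha_t(\gamma)\circ\gamma^{-1}$ is not a coboundary, then $\alpha$ is not locally rigid.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ is locally rigid. Then its conjugacy class is open in the Polish space of smooth actions. By Effros' theorem \cite{Ef}, a continuous transitive action of a Polish group on a Polish space has open orbit maps. So there are conjugacies $\id+v_t$ from $\alpha$ to $\alpha_t$ with $v_t\to0$ in $C^\infty$.

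Write $\alpha_t(\gamma)=(\id+R_{t,\gamma})\circ\gamma$. The conjugacy equation reads $dv_t(\gamma)=R_{t,\gamma}\circ(\id+\gamma v_t)$. Hence $d(v_t/t)\to\beta$ in $C^\infty$ on $\cS$. Since $\cE$ is continuous and kills coboundaries, $\cE\beta=0$. So $\beta$ is a coboundary.
\end{proof}

\begin{proposition}\label{po:def}
If $\Gamma$ is ergodic and condition \textup{(c)} of Theorem \ref{th:1} fails, then there is a smooth family of actions through $\alpha$ whose derivative is not a coboundary.
\end{proposition}

\begin{proof}
If $b\colon\Gamma\to\RR^N$ is a non-trivial cocycle, take $\alpha_t(\gamma)x=\gamma x+tb(\gamma)$. Averaging over the torus shows that $b$ remains non-trivial in $W$.

Now let the kernel of a rank-one factor fix a real vector $w\ne0$. By neatness and ergodicity, $\Gamma^0$ preserves this factor and acts on it through an infinite cyclic group. Let $\Delta^0\subset\Gamma^0$ be the kernel of that action. Let $E$ be the space of all frequencies fixed by $\Delta^0$. It is a rank-one factor containing the given one, so $\Delta_E$ fixes $w$. By ergodicity, each element of $\Gamma^0\setminus\Delta^0$ expands all of $E\setminus0$.

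\smallskip
\noindent\emph{Commuting flows.} Let $E_i=\gamma_iE$ be the distinct translates of $E$, with $\gamma_1=1$. Let $\mathfrak a_i$ be the space of vector fields with frequencies in $E_i$ and with values fixed by $\Delta_{E_i}$. The groups $\gamma_i\Delta^0\gamma_i^{-1}$ are distinct kernels of surjections $\Gamma^0\to\ZZ$, so none contains another. Thus for $i\ne j$ some element of $\Delta_{E_i}$ has no eigenvalue $1$ on $E_j$. It follows that $E_i\cap E_j=0$, and that $E_j$ annihilates the vectors fixed by $\Delta_{E_i}$. So $[\mathfrak a_i,\mathfrak a_j]=0$.

\smallskip
\noindent\emph{Bending.} The infinite virtually cyclic group $\bar\Gamma=\Gamma_E/\Delta_E$ acts on $\mathfrak a_1$. It also acts on a simplicial line, without inversions and transitively on edges, with a finite edge stabilizer $\Phi$. Orient the edges equivariantly, and fix an edge $e_0$ and a vertex $o$. For a $\Phi$-invariant $Y\in\mathfrak a_1$ put $Y_{\gamma e_0}=\gamma Y$. For $\gamma\in\Gamma_E$ let $e_1,\dots,e_p$ be the path from $o$ to $\gamma o$, and put
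\[
z_t(\gamma)=\exp(\pm tY_{e_1})\circ\dots\circ\exp(\pm tY_{e_p}).
\]
The signs record the direction in which the edges are crossed. Then $z_t(\gamma\delta)=z_t(\gamma)\,\gamma z_t(\delta)\gamma^{-1}$.

For $\gamma\in\Gamma$ and each $i$, write $\gamma\gamma_j=\gamma_i\eta_i(\gamma)$, where $\gamma E_j=E_i$ and $\eta_i(\gamma)\in\Gamma_E$. Define
\[
\alpha_t(\gamma)=\Big(\prod_i\gamma_i\,z_t(\eta_i(\gamma))\,\gamma_i^{-1}\Big)\circ\gamma .
\]
Factors with different $i$ commute. So the identity for $z_t$ shows that $\alpha_t$ is an action. Let $\beta$ be its derivative.

\smallskip
\noindent\emph{Non-triviality.} Fix $g\in\Gamma^0\setminus\Delta^0$. There is a frequency $k\in E$ with trivial stabilizer in $\bar\Gamma$. Indeed, every element of $\bar\Gamma$ is $g^nx$ with $x$ in a finite set. If $g^nxk=k\neq0$, then $\abs n\le C\log2\abs k$ by Lemma \ref{le:rays}. So the lattice points of norm at most $T$ with non-trivial stabilizer lie in $O(\log T)$ proper subspaces, which cannot contain all of them.

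The element $g$ translates the line. Only the factor $i=1$ contributes to frequencies in $E\setminus0$. Hence
\begin{equation}\label{eq:obs}
\sum_{n\in\ZZ}(g^n\beta(g))(k)=\sum_e\pm Y_e(k),
\end{equation}
with the sum over all edges. For the complex field $Y=\sum_{x\in\Phi}x\,(we^{2\pi ik\cdot})$, the right side equals $\pm w$. So it is non-zero for the real or the imaginary part of $Y$. For a coboundary, the left side of \eqref{eq:obs} telescopes to zero.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:1}]
If (c) holds, Propositions \ref{po:main} and \ref{po:crit} give \eqref{eq:key}. Proposition \ref{po:kam} then gives (a) and the last assertion. For a cocycle $R$, inequality \eqref{eq:key} gives $R=d\Omega R$, which proves (b). If (c) fails, then (b) fails by Proposition \ref{po:def}, and (a) fails by Lemma \ref{le:def}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
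(1) Let $H_1,H_2$ be the two subgroups. Their intersection is abelian. The frequencies with finite $H_i$-orbit span a proper $\Gamma$-invariant subspace, so $H_i$ is ergodic. There is no rank-one factor, since it would be the whole space.

By Clifford's theorem, $\RR^N$ is a semisimple $H_2$-module. It has no fixed vector. So some element $\sum_ja_j(1-y_j)$, with $y_j\in H_2$ and $a_j\in\RR[H_2]$, acts as the identity. Let $b\colon\Gamma\to\RR^N$ be a cocycle. For $x\in H_1$ we have $(1-y_j)b(x)=(1-x)b(y_j)$, and so $b(x)=(1-x)\sum_ja_jb(y_j)$. After subtracting a coboundary, $b$ vanishes on $H_1$. It then takes values in $(\RR^N)^{H_1}=0$.

(2) Take $H_1=H_2=H$, the given subgroup. By ergodicity $H_0(H,\RR^N)=0$. For a nilpotent group and a finite-dimensional module, this implies that all cohomology groups vanish \cite{Ro}. The inflation-restriction sequence gives $H^1(\Gamma,\RR^N)=0$.
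\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
The kernel of $\cL$ is $dW$, on which the continuous operator $\cE$ vanishes. The range of $\cL$ is closed. By the open mapping theorem for Fr\'echet spaces, $\norm{\cE R}_{C^0}\le C\norm{\cL R}_{C^s}$ for some $s\geq1$. Interpolation gives \eqref{eq:key} with $\theta=1/2$ and $s_1=2s$. Now apply Proposition \ref{po:kam}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
\textbf{The groups.} Let $Q_0=\langle x_1,\dots,x_m\mid r_1,\dots,r_p\rangle$ have unsolvable word problem. After adding a generator we may assume that $r_1=x_1$. Let $F$ be the free group on $x_0,\dots,x_m$, and let $M$ be the kernel of $F\to Q=Q_0*\langle x_0\rangle$. The fiber product
\[
P=\{(y,y')\in F\times F:\ y=y'\text{ in }Q\}
\]
is generated by the elements $(x_i,x_i)$ and $(r_j,1)$ \cite{Mi}. It contains $a=(x_1,1)$, $b=(1,x_1)$ and $x=(x_0,x_0)$. Let $G$ be the HNN extension of $F\times F$ in which the stable letter $t$ centralizes $Z_0=\langle(x_0,1),(1,x_0)\rangle$. This is a right-angled Artin group, so it has a faithful representation $\rho_0$ by integer matrices \cite{HW}.

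Let $\Sigma$ be the multiplicative group generated by the eigenvalues of $\rho_0(a)$, $\rho_0(b)$ and $\rho_0(x)$. It is finitely generated and Galois invariant. In a number field of large unit rank, choose units $u_1,u_2$ that are multiplicatively independent modulo $\Sigma$. Let $G$ act on the ring of integers of this field as follows: $a$ and $(x_0,1)$ multiply by $u_1$, $b$ multiplies by $u_2$, and the other generators act trivially. Take the tensor product of this representation with $\rho_0$. It is faithful, since $\langle u_1,u_2\rangle$ is torsion-free. So we may regard $G$ as a subgroup of $GL(N,\ZZ)$. By the choice of the units, $x$ and all non-trivial elements of $\langle a,b\rangle$ are ergodic.

For a word $w$ in $x_1^{\pm1},\dots,x_m^{\pm1}$ put
\[
t_w=(w,1)\,t\,(w,1)^{-1},\qquad\Gamma_w=\langle P,t_w\rangle.
\]
This group is ergodic, and its generators are computable from $w$. It suffices to show that it is locally rigid if and only if $w=1$ in $Q_0$.

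\smallskip
\noindent\textbf{The case $w=1$ in $Q_0$.} Here $\Gamma_w=\langle P,t\rangle$. Let $\beta$ be a cocycle with values in $\cW$ or in $\RR^N$. In both modules an ergodic element has no non-zero invariant, by Lemma \ref{le:inv} applied to a power. The group $\langle a,b\rangle$ has no rank-one factor, so its first cohomology with values in $\cW$ vanishes by Proposition \ref{po:main}. With values in $\RR^N$ it vanishes because $1-a$ is invertible. So we may assume that $\beta(a)=\beta(b)=0$.

If $y$ is ergodic and $\beta(y)=\beta(\gamma^{-1}y\gamma)=0$, then $y\beta(\gamma)=\beta(\gamma)$, and so $\beta(\gamma)=0$. Taking $y=b$ shows that $\beta$ vanishes on $M\times1$. Taking $y=a$ then shows that it vanishes on $P$. Taking $y=x$ gives $\beta(t)=0$. Thus both cohomology groups of $\Gamma_w$ vanish. Propositions \ref{po:crit} and \ref{po:kam} give local rigidity.

\smallskip
\noindent\textbf{The case $w\ne1$ in $Q_0$.} In the free product $Q$, the equation $wx_0^iw^{-1}=x_0^j$ forces $i=j=0$. So $P$ meets $(w,1)Z_0(w,1)^{-1}$ trivially. By Britton's lemma, $\Gamma_w=P*\langle t_w\rangle$. Hence there is a cocycle with values in $\RR^N$ that vanishes on $P$ but not at $t_w$. It is not a coboundary, because $P$ fixes no non-zero vector. By Proposition \ref{po:def} and Lemma \ref{le:def}, $\Gamma_w$ is not locally rigid.
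\end{proof}

\end{document}
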